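\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\OO{\mathcal{O}}
\def\KK{\mathcal{K}}
\def\NN{\mathcal{N}}
\def\pp{\mathfrak{p}}
\def\eps{\varepsilon}

\begin{document}

\title[Seshadri constants on powers of an elliptic curve]{Asymptotically maximal Seshadri constants\\ on powers of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a fixed elliptic curve with complex multiplication by a maximal order of discriminant at most $-292$. We prove that $E^g$ carries a principal polarization with Seshadri constant $(1-o(1))\sqrt[g]{g!}$. Thus the volume bound is attained asymptotically by completely decomposable abelian varieties defined over a single quartic field. The main step is a lower bound in terms of periods, valid for every polarization on $E^g$. By using sublattices of bounded rank instead of single periods, it replaces the constant $1/4$ of Lazarsfeld's inequality with the optimal constant $1-o(1)$.
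\end{abstract}

\maketitle

\section{Introduction}

Let $(A,L)$ be a polarized complex abelian variety of dimension $g$. Its \emph{Seshadri constant} is
$$\eps(A,L)=\inf_{C\ni 0}\frac{L\cdot C}{\mult_0C},$$
where $C$ runs over the irreducible curves through the origin (see \cite[Chapter 5]{PAG}). If $L$ has type $(d_1,\dots,d_g)$, then
\begin{equation}\label{upper}
\eps(A,L)\leq\sqrt[g]{L^g}=\sqrt[g]{g!\,d_1\cdots d_g}.
\end{equation}

Exact values are known mostly in low dimension: for surfaces of Picard number one \cite{Bau99}, for principally polarized threefolds \cite{BaSz}, and for certain self-products $E\times E$ \cite{BaSc}. In large dimension one has estimates in terms of periods. Write $A=V/\Lambda$, and normalize the hermitian norm on $V$ so that $c_1(L)$ is represented by $\omega=\frac{i}{2\pi}\partial\bar\partial|z|^2$. In 1996 Lazarsfeld \cite{Laz} proved that
\begin{equation}\label{laz}
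\eps(A,L)\geq\frac14\min_{0\neq\lambda\in\Lambda}|\lambda|^2.
\end{equation}
Combined with the averaging argument of Buser and Sarnak \cite{BuSa}, which Bauer \cite{Bau98} extended to all types in 1998, this produces varieties with $\eps(A,L)\geq\frac14\sqrt[g]{2L^g}$. That estimate is still in use, see e.g.\ \cite{Alv}. The factor $4$ arises because the proof of \eqref{laz} needs the balls around the lattice points to be disjoint. The recent theorems of OpenAI on maximal Seshadri constants, presented in \cite{Ito}, require many points and do not apply to one.

We study the gap between \eqref{upper} and \eqref{laz} for special varieties.

\begin{problem}
Can the factor $4$ be removed by a condition on the periods? In particular, are there principally polarized abelian varieties over one fixed number field with $\eps(A,L)=(1-o(1))\sqrt[g]{g!}$ as $g\to\infty$?
\end{problem}

A bound for the general point of the moduli space $\mathcal A_g$ would not answer this. Seshadri constants may drop under specialization, and for large $g$ the space $\mathcal A_g$ is of general type, so its points over a number field are not expected to be Zariski dense.

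Throughout, $K\subset\CC$ is an imaginary quadratic field of discriminant $-D$ with ring of integers $\OO$, and $E=\CC/\OO$. The other curves with endomorphism ring $\OO$ are Galois conjugates of $E$. Our main result is the following.

\begin{theorem}\label{main}
Let $D\geq292$. For each $g$ fix a type $(d_1,\dots,d_g)$, in such a way that $\log d_g=o(g)$. Then $E^g$ has a polarization $L$ of this type with
$$\eps(E^g,L)=(1-o(1))\sqrt[g]{L^g}\qquad(g\to\infty).$$
In particular, over $\QQ(\sqrt{13},\sqrt{-31})$ there are principally polarized abelian varieties of dimension $g$ with Seshadri constant $(1/e+o(1))\,g$.
\end{theorem}

By a \emph{lattice} we always mean a discrete $\OO$-submodule $M$ of a hermitian space, and ranks are taken over $\OO$. If $M=\bigoplus\mathfrak a_ix_i$ with fractional ideals $\mathfrak a_i$, we put $\det M=\prod\Nm\mathfrak a_i\cdot\det(\langle x_i,x_j\rangle)$. Theorem \ref{main} rests on the next statement, in which $L$ is arbitrary.

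\begin{theorem}\label{periods}
Let $0<\delta<\frac12$ and let $\ell$ be an integer with $(1-\delta)^\ell\leq\delta$. Let $(A,L)$ be a polarized abelian variety whose period lattice $\Lambda$ is stable under $\OO$. Suppose that, for some $R>0$,
$$\det M\geq R^{\rk M}\quad\text{for all sublattices $M\subset\Lambda$ with $\rk M\leq2\ell$.}$$
Then every irreducible curve $C$ with $L\cdot C<(1-3\delta)R\mult_0C$ lies in an abelian subvariety of dimension less than $\ell$. If moreover $D\geq292$, then
$$\eps(A,L)\geq(1-3\delta)R.$$
\end{theorem}

Under this hypothesis \eqref{laz} gives only $R/4$. Note that $\ell$ does not depend on $g$. By \eqref{upper} and Lemma \ref{count} below, no choice of $\ell$ allows a constant greater than $1$ in place of $1-3\delta$.

In the proof the balls around the lattice points overlap, as they do in list decoding. Near each point of $V$ we single out a sublattice of bounded rank which accounts for the overlaps, and we show that the remaining lattice points have no effect there.

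Our results are asymptotic, and we do not decide whether equality occurs in \eqref{upper}. Some condition on $D$ is needed in Theorem \ref{main}. Indeed, Blichfeldt's bound \cite{Bli} gives a period $\lambda\ne0$ with $|\lambda|^2\leq(2+o(1))\sqrt[g]{L^g}$, and $\CC\lambda$ projects to an elliptic curve of degree at most $\frac{\sqrt D}{2\pi}|\lambda|^2$. So the theorem fails for $D\leq8$. The range $11\leq D\leq291$ is left open.

\section{A lemma on envelopes}

On a hermitian space of dimension $n$ we use the measure $\vol=\omega^n/n!$, so the unit ball has volume $1/n!$. Put
$$\kappa=\vol(\CC/\OO)=\frac{\sqrt D}{2\pi}.$$
For a lattice $N$ with complex span $N_\CC$ we have $\vol(N_\CC/N)=\kappa^{\rk N}\det N$, and $\det0=1$. If $N_1\subset N$ is saturated, we identify $N/N_1$ with the projection of $N$ to the orthogonal complement of $N_1$. Then $\det N=\det N_1\cdot\det(N/N_1)$. An isomorphism of lattices which does not increase lengths does not increase determinants. Writing $N_1\vee N_2$ for the saturation of $N_1+N_2$, we get the inequality of Stuhler and Grayson \cite{Gra} for saturated sublattices:
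\begin{equation}\label{submod}
\det(N_1\vee N_2)\det(N_1\cap N_2)\leq\det N_1\det N_2.
\end{equation}
If $N$ has rank $r$ and $\Gamma\subset\CC^n$ is a lattice of rank $n$, then $\Hom_\OO(N,\Gamma)$ has covolume
\begin{equation}\label{covol}
\vol(\CC^n/\Gamma)^r(\det N)^{-n}
\end{equation}
in $\Hom_\CC(N_\CC,\CC^n)$ with the Hilbert--Schmidt metric.

Call a lattice \emph{sparse} if all its sublattices have determinant at least $1$. If $N_1$ and $N/N_1$ are sparse, then so is $N$. Indeed, for $S\subset N$ the injection $S/(S\cap N_1)\to N/N_1$ does not increase lengths.

Fix $0<m<1$. For a finite subset $P$ of a hermitian space, let $U_P$ be the supremum of all plurisubharmonic (psh) functions $v$ such that
$$v(z)\leq|z|^2\ \text{ everywhere},\qquad v(z)\leq m\log|z-x|^2+O(1)\ \text{ near each }x\in P.$$
By the three circles theorem each such $v$ satisfies
\begin{equation}\label{pole}
v(z)\leq m\log|z-x|^2+(|x|+1)^2\qquad(x\in P,\ |z-x|\leq1).
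\end{equation}
So the upper semicontinuous regularization of $U_P$ is again such a function. Hence $U_P$ is psh and satisfies \eqref{pole}. Put $u(P,z)=U_P(z)-|z|^2\leq0$.

\begin{lemma}\label{env}
(1) If $f$ is a complex affine map whose linear part has norm at most $1$, and $f(P)\subset P'$, then $u(P,z)\geq u(P',f(z))$. In particular $u(P,z)$ depends only on the Gram matrix of the vectors $x-z$, $x\in P$.

(2) For $P\subset\CC^n$ and $\eta>0$ we have $\vol\{z: u(P,z)<-\eta\}\leq2|P|\,m^n/n!$.
\end{lemma}

\begin{proof}
(1) Since $|z+b|^2-|z|^2$ is pluriharmonic, $u$ is invariant under translations, and we may assume $z=0$ and $f(0)=0$. Then $U_{P'}\circ f$ is either identically $-\infty$ or one of the functions defining $U_P$. For the last claim use the inclusion of the span of $P$ and the orthogonal projection onto it.

(2) Consider the Hilbert space of entire functions with $\|F\|^2=\int|F|^2e^{-k|z|^2}d\vol$. Its reproducing kernel is $k^ne^{k\langle z,z'\rangle}$. The functions vanishing to order at least $km$ on $P$ form a subspace of codimension $c_k\leq(1+o(1))|P|(km)^n/n!$. Let $B(z)$ be the maximum of $|F(z)|^2e^{-k|z|^2}$ over the unit ball of this subspace. Then $B\leq k^n$ and $\int(k^n-B)\,d\vol=c_k$, so $B\geq k^n/2$ outside a set of volume at most $2c_k/k^n$.

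For $F$ in that unit ball we have $\frac1k\log(|F|^2/k^n)\leq U_P$. Hence $u(P,z)\geq-\frac1k\log2$ wherever $B(z)\geq k^n/2$. Now let $k\to\infty$.
\end{proof}

The next lemma uses the classical averaging over sublattices of prime index, cf.\ \cite{Loe}.

\begin{lemma}\label{cover}
Let $N$ be a sparse lattice of rank $r$ and let $0<\mu<1$. Let $\KK\subset\Hom_\CC(N_\CC,\CC^n)$ be the set of maps of operator norm at most $1$. For large $n$ there is a lattice $\Gamma\subset\CC^n$ of rank $n$ and covolume $\mu^n/n!$ such that $\KK+\Hom_\OO(N,\Gamma)$ has density at least $e^{-o(n)}$.
\end{lemma}

\begin{proof}
Put $S(\Gamma)=\sum_{h\in\Hom_\OO(N,\Gamma)}\vol(\KK\cap(\KK+h))$. We shall find $\Gamma$ of the given covolume with
\begin{equation}\label{second}
S(\Gamma)\leq2\vol(\KK)\,(\mu^{-r}\det N)^n.
\end{equation}
This is enough. By \eqref{covol} and the Cauchy--Schwarz inequality for the periodization of the indicator of $\KK$, the density is then at least $\frac12(n!)^r\vol(\KK)$. Moreover, $r$ independent random vectors in the unit ball of $\CC^n$ are nearly orthogonal, so with probability tending to $1$ they form a matrix of norm at most $1+o(1)$. Scaling gives $(n!)^r\vol(\KK)\geq e^{-o(n)}$.

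Fix $n>r$. Let $\pp$ be a prime of $\OO$ of large norm $q$, and choose $\sigma>0$ so that $\Gamma_0=\sigma\OO^n$ has covolume $\mu^n/(n!\,q)$. Let $\Gamma$ be the kernel of a uniformly random non-zero linear map $\Gamma_0\to\OO/\pp$.

Only maps $h\in\Hom_\OO(N,\Gamma_0)$ of norm at most $2$ can contribute to $S(\Gamma)$. On a fixed $K$-basis contained in $N$, the minors of $h/\sigma$ are elements of $\OO$ of norm $O(\sigma^{-2r})=O(q^{r/n})$, which is less than $q$. So an $h$ of rank $j$ has rank $j$ modulo $\pp$, and $h(N)\subset\Gamma$ with probability at most $q^{-j}$.

Group the maps $h$ by their kernel $N_1$. Let $Q=N/N_1$ have rank $j$, and let $\KK_Q$ be the set of maps $Q_\CC\to\CC^n$ of norm at most $1$. If $f$ and $f-h$ lie in $\KK$, then $h|_{Q_\CC}\in f|_{Q_\CC}+\KK_Q$. Thus the expected contribution of $N_1$ to $S(\Gamma)$ is at most $q^{-j}\vol(\KK)\,T$, where $T$ is the largest number of points of $\Hom_\OO(Q,\Gamma_0)$ in a translate of $\KK_Q$. As $\vol(\KK_Q)\leq(n!)^{-j}$, formula \eqref{covol} bounds the ratio of this volume to the covolume by
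$$T_0=q^j(\mu^{-j}\det Q)^n.$$
For fixed $N_1$ and $q\to\infty$ we have $T\leq(1+o(1))T_0$.

We also need a bound uniform in $N_1$. If $N_1$ contributes at all, then the coordinates of some $h$ of norm at most $2$ span the dual of $Q_\CC$. So $\Hom_\OO(Q,\Gamma_0)$ contains a real basis of bounded vectors, and has a fundamental domain inside a bounded multiple of $\KK_Q$. In this case $T\leq cT_0$ with $c$ independent of $N_1$ and $q$.

By dominated convergence,
$$\limsup_{q\to\infty}\ \mathbb E\,S(\Gamma)\leq\vol(\KK)\,(\mu^{-r}\det N)^n\sum_{N_1}\left(\frac{\mu^{\rk N_1}}{\det N_1}\right)^n,$$
provided that the sum over all saturated $N_1$ converges. It does for large $n$, because $N_1$ is determined by a vector of $\bigwedge_\ZZ N$ of length $(\pi\kappa)^{\rk N_1}\det N_1$. Since $N$ is sparse, each term with $N_1\neq0$ decreases to $0$ as $n\to\infty$. So the sum tends to $1$, and \eqref{second} follows.
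\end{proof}

\begin{proposition}\label{sparse}
Let $N$ be a sparse lattice, $\chi:N\to\OO$ a linear map, and $P\subset\chi^{-1}(1)$ a finite set. Then $u(P,0)=0$.
\end{proposition}

\begin{proof}
Suppose that $u(P,0)<-\eta<0$. Choose $m<\mu<1$ and take $\Gamma\subset\CC^n$ from Lemma \ref{cover}. Averaging over $b\in\Hom_\CC(N_\CC,\CC^n)$, we find a $b$ for which the $\Gamma$-periodic set
$$G=\{z\in\CC^n:\ b-\chi(\cdot)z\in\KK+\Hom_\OO(N,\Gamma)\}$$
has density at least $e^{-o(n)}$. For $z\in G$ there is an $f\in\KK$ with $z+f(P)\subset b(P)+\Gamma$.

Let $P_T$ be the part of $b(P)+\Gamma$ in the ball of radius $T+\max_{x\in P}|x|$. By Lemma \ref{env}(1) we have $u(P_T,z)<-\eta$ for all $z\in G$ with $|z|\leq T$. Apply Lemma \ref{env}(2) and let $T\to\infty$. It follows that $G$ has density at most $2|P|(m/\mu)^n$, which is impossible for large $n$.
\end{proof}

\section{A bound for $\eps(A,L)$}

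Here we prove Theorem \ref{periods}. Curves in small abelian subvarieties are handled by Nakamaye's differentiation argument \cite{Nak} (see also \cite{Oht}), which we recall.

\begin{lemma}\label{nak}
If an irreducible curve $C\ni0$ generates an abelian subvariety $B$ of dimension $r$, then $\eps_C=L\cdot C/\mult_0C$ satisfies $\eps_C\geq\frac1r\sqrt[r]{L^r\cdot B}$.
\end{lemma}

\begin{proof}
Let $0\neq s\in H^0(B,kL)$ and $y\in B$, and let $b$ be the order of $s$ at a general point of $y+C$. Some derivative of $s$ of order $b$ along invariant vector fields is a non-zero section of $kL$ on $y+C$. Hence $kL\cdot C\geq(\ord_ys-b)\mult_0C$, and so $\ord_{y+x}s\geq\ord_ys-k\eps_C$ for all $x\in C$. Every point of $B$ is a sum of $r$ points of $C$, so $\ord_0s\leq rk\eps_C$. On the other hand, a dimension count gives an $s$ with $\ord_0s\geq k\sqrt[r]{L^r\cdot B}-o(k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{periods}]
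In Steps 1--4 we divide the hermitian form by $(1-\delta)R$. With $\rho=(1-\delta)^{-1}$ the hypothesis becomes
\begin{equation}\label{hyp}
\det M\geq\rho^{\rk M}\quad(\rk M\leq2\ell),\qquad\rho^\ell\geq1/\delta.
\end{equation}
We add one variable. Write points of $\widehat V=V\oplus\CC$ as $z=(x,\zeta)$, and put $t=|\zeta|^2$. Let $\widetilde\Lambda=\Lambda\oplus\OO$. For $t>0$ the map $\iota_z(\lambda,a)=\lambda-az$ embeds $\widetilde\Lambda$ in $\widehat V$ as a lattice.

\medskip\noindent\emph{Step 1. A psh function for each submodule.}
The following use of free amalgams is modelled on Hrushovski's construction \cite{Hru}. Let $N\subset\widetilde\Lambda$ be saturated. An \emph{$N$-configuration} consists of a sparse lattice $Q$, two $\OO$-linear maps $\alpha:Q\to\widehat V$ and $\beta:Q\to\OO$, and a finite set
$$P\subset\{(\lambda+\alpha(q),q):\ (\lambda,a)\in N,\ q\in Q,\ a+\beta(q)=1\}\subset\widehat V\oplus Q_\CC.$$
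Define $\psi_N(z)=\inf U_P(z,0)$, the infimum over all $N$-configurations.

Two configurations combine into one, by taking the orthogonal sum of the lattices $Q$ and the union of the sets $P$. By Lemma \ref{env}(1) the functions $U_P(\cdot,0)$ therefore form a downward directed family. So $\psi_N$ is psh or identically $-\infty$. For $t>0$ it has three properties.
\begin{itemize}
\item[(a)] $\psi_0(z)=|z|^2$.
\item[(b)] If $N\subset N'$ and $\iota_z(N')/\iota_z(N)$ is sparse, then $\psi_N(z)=\psi_{N'}(z)$.
\item[(c)] Let $T(z)=T_0z+b$ with $T_0$ unitary on $\widehat V$. If $(\lambda,a)\mapsto(T_0\lambda+ab,a)$ maps $N$ onto $N'$, then $\psi_{N'}(Tz)-|Tz|^2=\psi_N(z)-|z|^2$.
\end{itemize}
To see them, attach to a configuration the lattice
$$Y=\{(\lambda-az+\alpha(q)-\beta(q)z,\ q):\ (\lambda,a)\in N,\ q\in Q\}$$
with the linear form $\chi=a+\beta(q)$. Then $P-(z,0)$ is a finite subset of $\chi^{-1}(1)$. The isomorphism $Y/\iota_z(N)\to Q$ does not increase lengths, so $Y/\iota_z(N)$ is sparse. For $N=0$, Proposition \ref{sparse} gives (a).

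In (b) clearly $\psi_{N'}\leq\psi_N$. Conversely, take an $N'$-configuration with its pair $(Y,\chi)$. The lattice $Q'=Y/\iota_z(N)$ is an extension of sparse lattices, hence sparse. It is a projective module, so there is a linear section $q'\mapsto\gamma(q')+q'\in Y$ with $\gamma(q')\in\iota_z(N)_\CC$. Put
$$\beta'(q')=\chi(\gamma(q')+q'),\qquad\alpha'(q')=\gamma(q')+\beta'(q')z.$$
The pair attached to $N$ and $(Q',\alpha',\beta')$ is isometric to $(Y,\chi)$. Transporting $P$ gives an $N$-configuration with the same value at $z$, by Lemma \ref{env}(1). This proves (b). For (c), replace $\alpha$ by $T_0\alpha+\beta(\cdot)b$.

\medskip\noindent\emph{Step 2. Gluing.}
Let $\NN$ be the set of saturated submodules of $\widetilde\Lambda$ of rank at most $2\ell$, and put $w_N(z)=\det\iota_z(N)$. Then $w_0=1$, and $w_N>1$ if $0\neq N\subset\Lambda$.

For $N\in\NN$ not contained in $\Lambda$, let $M=N\cap\Lambda$ and let $\mathfrak a\ne0$ be the projection of $N$ to $\OO$. The points $\lambda/a$ with $(\lambda,a)\in N$, $a\neq0$, span an affine subspace $W_N\subset V$ with direction $M_\CC$, and $W_N$ determines $N$. We have
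\begin{equation}\label{weight}
w_N(z)=s_N\bigl(\dist(x,W_N)^2+t\bigr),\qquad s_N=\Nm\mathfrak a\cdot\det M\geq\rho^{\rk N-1}\geq1.
\end{equation}
Since $W_N$ meets $(\Nm\mathfrak a)^{-1}\Lambda$, the subspaces $W_N$ with $s_N$ bounded project to finitely many translates of abelian subvarieties of $A$. So
$$w=\min_{N\in\NN}w_N$$
is, locally on $\{t>0\}$, a minimum of finitely many of the $w_N$. Call $N$ \emph{minimal} at $z$ if $w_N(z)=w(z)$. In that case $\iota_z(N')/\iota_z(N)$ is sparse for every $N'\in\NN$ containing $N$, and (b) gives
\begin{equation}\label{stable}
\psi_N(z)=\psi_{N'}(z).
\end{equation}

Let $\Omega=\{t>\delta w\}$. If $N\neq0$ is minimal at a point of $\Omega$, then $s_Nt\leq w<t/\delta$. Hence $s_N<1/\delta$, and $\rk N\leq\ell$ by \eqref{hyp} and \eqref{weight}. Thus for $N,N'$ minimal at $z_0\in\Omega$ we have $N\vee N'\in\NN$, and \eqref{submod} shows that $N\vee N'$ is minimal too. So there is a largest minimal submodule $N^*$ at $z_0$.

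Every submodule which is minimal at a point close to $z_0$ is minimal at $z_0$, and hence lies in $N^*$. By \eqref{stable}, the rule
$$\varphi(z)=\psi_N(z),\qquad N\text{ minimal at }z,$$
defines a function on $\Omega$ which equals $\psi_{N^*}$ near $z_0$. For $t\geq1$ the zero module is minimal, so $\varphi=\psi_N=|z|^2$ there for all $N\in\NN$. In particular none of these $\psi_N$ is identically $-\infty$, and $\varphi$ is psh. By (c), $\varphi-|z|^2$ is $\Lambda$-periodic and depends only on $(x,t)$. The same holds for $w$.

\medskip\noindent\emph{Step 3. The slope in the extra variable.}
Fix $x$. The function $w/t$ is non-increasing, so $I_x=\{t:t>\delta w\}$ is an interval containing $[1,\infty)$. On it $\varphi$ is finite and convex in $\log t$, being a radial subharmonic function of $\zeta$. We claim that the right derivative satisfies
\begin{equation}\label{slope}
w\,\partial_t\varphi\leq1\qquad\text{on }I_x.
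\end{equation}
Equality holds for $t\geq1$, so it suffices to show that $w\,\partial_t\varphi$ is non-decreasing.

The interval $I_x$ has a locally finite subdivision into intervals on each of which one $N$ is minimal. At the division points $w$ is continuous, and $\partial_t\varphi$ can only jump upwards. On an interval with $N=0$ we have $w\,\partial_t\varphi=1$.

Suppose that $N\neq0$. Let $x_0$ be the point of $W_N$ nearest to $x$, and put $d=|x-x_0|$. On the orthogonal complement of $M_\CC$ in $\widehat V$, the function
$$y\longmapsto\psi_N(x_0+y)-|x_0+y|^2+|y|^2$$
is psh. It is unitarily invariant, by (c) applied to the isometries fixing $W_N$ pointwise. So it equals $G(\log|y|^2)$ with $G$ convex. On our interval
$$\varphi=G\bigl(\log(d^2+t)\bigr)+|x|^2-d^2,\qquad w\,\partial_t\varphi=s_N\,G'\bigl(\log(d^2+t)\bigr).$$
The last expression is non-decreasing, which proves \eqref{slope}.

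\medskip\noindent\emph{Step 4. Removing the extra variable.}
Let $Z$ be the union of the $W_N$ with $N\in\NN$ and $s_N<1/\delta$. Its image in $A$ is a finite union of translates of abelian subvarieties of dimension less than $\ell$. We may assume $Z\neq V$. For $x\notin Z$ we form the Legendre transform
$$\Phi(x)=\inf_{t\in I_x}\bigl(\varphi(x,t)-2\delta\log t\bigr).$$
We use Kiselman's minimum principle \cite{Kis}: if $F(x,\tau)$ is psh on the product of a ball and a half-plane $\{\operatorname{Re}\tau>c\}$ and does not depend on $\operatorname{Im}\tau$, then $\inf_\tau F$ is psh or identically $-\infty$.

Let $x_1\notin Z$. By Step 2, every $t\in I_{x_1}$ exceeds $\delta\min(1,\dist(x_1,Z)^2)$. So the left end of $I_{x_1}$ is positive, and $t=\delta w$ there. Choose $t_1$ with $\delta<t_1/w(x,t_1)<2\delta$ for all $x$ in a small ball around $x_1$. For such $x$ and for $t\in I_x$ with $t\leq t_1$, inequality \eqref{slope} gives
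$$t\,\partial_t\varphi\leq t/w<2\delta.$$
Thus on this ball the infimum may be taken over $t>t_1$. It is finite, since $\varphi=|x|^2+t$ for $t\geq1$. By the minimum principle with $\zeta=e^\tau$, the function $\Phi$ is psh on $V\setminus Z$. Taking $t=1$ gives $\Phi\leq|x|^2+1$, so $\Phi$ extends to a psh function on $V$, and $\Phi-|x|^2$ descends to $A$.

Let $N_0=0\oplus\OO$, so that $w_{N_0}=|z|^2$. For small $x\notin Z$ take $t=|x|^2$. Then $w\leq2t$, so $t\in I_x$. If $N$ is minimal at this point, \eqref{stable} and \eqref{pole} give
$$\varphi=\psi_{N\vee N_0}\leq U_{\{0\}}\leq m\log(2t)+1.$$
Hence $\Phi(x)\leq(m-2\delta)\log|x|^2+O(1)$ near $0$. We take $m>2\delta$.

Let $C\ni0$ be an irreducible curve not contained in the image of $Z$. On its normalization, $\omega+\frac i{2\pi}\partial\bar\partial(\Phi-|x|^2)$ is a positive measure of total mass $\int_C\omega$. The points over $0$ carry mass at least $(m-2\delta)\mult_0C$. The set $Z$ does not depend on $m$, so we may let $m\to1$. Returning to the original metric, we obtain
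$$L\cdot C\geq(1-2\delta)(1-\delta)R\mult_0C\geq(1-3\delta)R\mult_0C.$$
Every other irreducible curve through $0$ lies in an abelian subvariety of dimension less than $\ell$. This is the first assertion.

\medskip\noindent\emph{Step 5. Small abelian subvarieties.}
Let $C$ generate an abelian subvariety $B$ of dimension $r<\ell$. The periods of $B$ form a sublattice $M\subset\Lambda$ of rank $r$, and $L^r\cdot B=r!\,\kappa^r\det M\geq r!\,(\kappa R)^r$. Since $r!\geq(r/e)^r$, Lemma \ref{nak} gives $\eps_C\geq\kappa R/e$. For $D\geq292>4\pi^2e^2$ this is at least $R$.
\end{proof}

\section{A counting lemma}

We now construct period lattices to which Theorem \ref{periods} applies. They are lifted from random self-dual codes, by the method known as Construction A \cite{CS}.

\begin{lemma}\label{count}
Fix $0<\delta<1$, an integer $r_0\geq1$, and types with $\log d_g=o(g)$. Put $\Delta=d_1\cdots d_g$ and $R=(1-\delta)\sqrt[g]{g!\,\Delta}$. For large $g$ there is a polarization of type $(d_1,\dots,d_g)$ on $E^g$ whose period lattice satisfies $\det M\geq R^{\rk M}$ for all sublattices $M$ of rank at most $r_0$.
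\end{lemma}

\begin{proof}
All constants below depend only on $K$, $r_0$ and $\delta$. By the Chebotarev theorem for the Hilbert class field, for large $g$ there is a split prime $p=\pp\bar\pp$ with $\pp$ principal and
$$(gd_g)^{2r_0+1}\leq p\leq2(gd_g)^{2r_0+1}.$$
In particular $p=e^{o(g)}$. Give $\CC^g$ the form $\langle y,y'\rangle=\sum d_iy_i\bar y_i'$, and give $\FF_p^g=(\OO/\pp)^g$ the bilinear form $\sum d_iy_iy_i'$. For a uniformly random subspace $S\subset\FF_p^g$ of dimension $k=\lfloor g/2\rfloor$ put
$$\Lambda=\{y\in\OO^g:\ y\bmod\pp\in S,\quad\bar y\bmod\pp\in S^\perp\}.$$
This module has index $p^g$ in $\OO^g$. It is free because $\pp$ is principal, so $\CC^g/\Lambda\simeq E^g$.

On $\Lambda$ the form $\langle\,,\rangle$ takes values in $p\OO$. As $\operatorname{Im}\OO=\pi\kappa\ZZ$, the $2$-form $\omega$ of the metric $\langle\,,\rangle/(\kappa p)$ is integral on $\Lambda$. Its Pfaffian is $\Delta$, so it is unimodular at $p$. At every other prime it agrees up to a unit with a form of type $(d_1,\dots,d_g)$ on $\OO^g$. Hence it is a polarization of this type.

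We continue in the unscaled metric and put $X=\kappa pR$. We must show that, with positive probability, $\Lambda$ has no sublattice $M$ of rank $r\leq r_0$ with $\det M<X^r$.

Suppose that $M$ is such a sublattice. If it contains $y\neq0$ with $|y|^2<X$, replace $M$ by $\OO y$. Otherwise Minkowski's two theorems show that $\det M\geq cX^r$ and that $M$ contains $r$ vectors, independent over $K$, of squared length $O(X)$. These generate a submodule of bounded index. In both cases $M=F(M')$, where $M'\subset\CC^r$ belongs to a fixed finite list of lattices and $F\in\Hom_\OO(M',\OO^g)$ is injective with
\begin{equation}\label{bad}
\|F\|^2\leq c_0X,\qquad\det M'\cdot\det(F^*F)<X^r.
\end{equation}
So we fix $M'$ and bound the expected number of such $F$ with $F(M')\subset\Lambda$.

Let $r_1,r_2$ be the ranks of $F$ modulo $\pp$ and $\bar\pp$, and put $j=2r-r_1-r_2$. The condition $F(M')\subset\Lambda$ says that $S$ contains a given subspace of dimension $r_1$ and lies in a given subspace of codimension $r_2$. The number of $b$-dimensional subspaces of $\FF_p^a$ lies between $p^{b(a-b)}$ and $4p^{b(a-b)}$. So the probability is at most
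\begin{equation}\label{prob}
4p^{-r_1(g-k)-r_2k+r_1r_2}\leq e^{o(g)}p^{-rg+jg/2}.
\end{equation}

First let $j=0$. By \eqref{covol}, the lattice $\Hom_\OO(M',\OO^g)$ has covolume $(\kappa^g\Delta)^r(\det M')^{-g}$. It has a fundamental domain of diameter $O(\sqrt{gd_g})=o(\sqrt X)$. Adding this domain to the region \eqref{bad} multiplies the two bounds there by $1+o(1)$.

To estimate the volume of the enlarged region, orthogonalize the columns of $F$. The squared length $t_i=O(X)$ of the $i$-th resulting vector has density $t_i^{g-i}/(g-i)!$, and $\prod t_i=\det(F^*F)$. The components along earlier columns contribute a factor $X^{O(1)}$. So the volume is at most $e^{o(g)}(X^r/\det M')^g(g!)^{-r}$, and the number of maps $F$ is at most
$$e^{o(g)}\left(\frac{X^g}{\kappa^g\,g!\,\Delta}\right)^r=e^{o(g)}\bigl((1-\delta)p\bigr)^{rg}.$$
By \eqref{prob} their expected contribution tends to $0$.

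Now let $j\geq1$. The $g$ coordinates of $F$ lie in a sublattice of index $p^j$ of $\Hom_\OO(M',\OO)$, and there are $p^{O(1)}$ such sublattices. The coordinates have length $O(\sqrt X)$, and they span the dual of $\CC^r$ since $F$ is injective. Therefore this sublattice has $O(X^r/p^j)$ vectors of such length. As $X=O(pgd_g)$, the expected contribution is at most
$$e^{o(g)}\bigl(c_1(gd_g)^rp^{-j/2}\bigr)^g\leq e^{o(g)}\bigl(c_1/\sqrt g\bigr)^g,$$
which also tends to $0$.
\end{proof}

\section{An existence result}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $0<\delta<\frac13$ and choose $\ell$ as in Theorem \ref{periods}. For large $g$ let $L$ be the polarization given by Lemma \ref{count} with $r_0=2\ell$. Theorem \ref{periods} yields
$$\eps(E^g,L)\geq(1-3\delta)(1-\delta)\sqrt[g]{L^g}.$$
Since $\delta$ is arbitrary, this and \eqref{upper} prove the first statement.

The curve $E$ has a model over the Hilbert class field $H$ of $K$, and all its endomorphisms are defined over $H$ \cite[Chapter II]{Sil}. A polarization of $E^g$ is a homomorphism $E^g\to(E^g)^\vee=E^g$, so it is defined over $H$ as well. Finally, $K=\QQ(\sqrt{-403})$ has class number $2$ and Hilbert class field $\QQ(\sqrt{13},\sqrt{-31})$, and $\sqrt[g]{g!}=(1/e+o(1))\,g$.
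\end{proof}

\end{document}
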